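\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\begin{document}
\parskip 1mm

\title[Sharp estimates for pluricanonical LCAK metrics]{Sharp estimates for the Lee form of pluricanonical locally conformally almost K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

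\begin{abstract}
Let $\theta$ be the Lee form of a compact pluricanonical locally conformally almost K\"ahler manifold, $T=\theta^\sharp$, $D$ the Levi-Civita connection and $N$ the Nijenhuis tensor. We prove that, in every dimension and for every $1<p<\infty$, the $L^p$ norms of $D\theta-N(T)$ and $N(T)$ differ at most by the factor $\max(p-1,\frac1{p-1})$, and that this factor is optimal. The case $p=2$ gives the criterion of Addison, Dr\u{a}ghici and Lejmi for $\theta$ to be parallel. We also obtain sharp substitutes at $p=1$ and $p=\infty$. The proof extends the sharp inequality for the Beurling--Ahlfors transform to maps from the plane into the Siegel space.
\end{abstract}

\maketitle

\section{Introduction}

An almost Hermitian structure $(g,J)$ on a manifold of real dimension $2n\geq4$ is locally conformally almost K\"ahler (LCAK for short) when its fundamental form $F=g(J\cdot,\cdot)$ satisfies $dF=\theta\wedge F$ for a closed $1$-form $\theta$, the Lee form. Write $T=\theta^\sharp$, let $D$ be the Levi-Civita connection, and let $N$ be the Nijenhuis tensor. Following~\cite{ADL}, the metric is called \emph{pluricanonical} if $D\theta$ is $J$-anti-invariant and the values of $N$ are orthogonal to $T$ and $JT$. For integrable $J$ this notion is due to Kokarev~\cite{Ko}, and on a compact manifold it then forces $D\theta=0$, by the work of A.~Moroianu and S.~Moroianu~\cite{MM} and of Ornea and Verbitsky~\cite{OV}.

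Addison, Dr\u{a}ghici and Lejmi~\cite{ADL} showed by examples that this conclusion fails without integrability. With $N(T)=g(N(T,\cdot),\cdot)$, they derived from a Bochner formula that a compact pluricanonical LCAK manifold satisfies
\begin{equation}\label{ADL}
\int_M|D\theta|^2\,F^n=2\int_Mg(N(T),D\theta)\,F^n,
\end{equation}
so that $\theta$ is parallel when the right-hand side vanishes~\cite[Theorem 20]{ADL}. A local criterion in terms of the curvature was later found by Cappelletti-Montano~\cite[Theorem 2.5]{CM}.

Equation~\eqref{ADL} says that $D\theta-N(T)$ and $N(T)$ have the same $L^2$ norm. We show that it is one member of a family of sharp inequalities, which measure how far $\theta$ is from being parallel at every order of integrability. Put $p^*=\max(p,\frac p{p-1})$.

\begin{thm*}(Theorem~\ref{main})
Let $(M,g,J,F,\theta)$ be a compact pluricanonical LCAK manifold. Let $\mu$ be the normalized Riemannian volume, or any other Borel probability measure invariant under the flows of $T$ and $JT$, and let $\|\cdot\|_p$ be the norm of $L^p(\mu)$.
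\begin{enumerate}[label=(\roman*)]
\item For every $1<p<\infty$,
$$\frac1{p^*-1}\,\|N(T)\|_p\;\leq\;\|D\theta-N(T)\|_p\;\leq\;(p^*-1)\,\|N(T)\|_p.$$
In particular, $\|D\theta\|_p\leq p^*\|N(T)\|_p$.
\item For every $r>0$, we have $r\,\mu\{|D\theta|\geq r\}\leq2\|N(T)\|_1$.
\item If $|N(T)|\leq\Lambda$ and $0<c<1/\Lambda$, then $\displaystyle\int_Me^{c|D\theta|}\,d\mu\leq\frac{1+c\Lambda}{1-c\Lambda}$.
\end{enumerate}
\end{thm*}

For $p=2$ and the Riemannian volume, (i) is exactly~\eqref{ADL}. The other exponents make the criterion of~\cite{ADL} stable in every $L^p$ norm, and the freedom in $\mu$ allows one to test the criterion against any invariant measure (Corollary~\ref{criterion}). The constants do not depend on the manifold or on its dimension, and they are already needed near a Vaisman metric.

\begin{thm*}(Theorem~\ref{sharp})
For every $n\geq2$, on the Hopf manifold $S^1\times S^{2n-1}$, both constants in the two-sided estimate (i), the constant $2$ in (ii), and the range $c<1/\Lambda$ in (iii) are optimal. No estimate $\|D\theta\|_p\leq C\|N(T)\|_p$ holds for $p=1$ or $p=\infty$.
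\end{thm*}

The starting point is the observation, used in~\cite{MM}, that $T$ and $JT$ generate an action of $\C$ which preserves $F$. Along an orbit, $J$ defines a map $u$ from $\C$ to the Siegel space, and $N(T)$ and $D\theta-N(T)$ become $u_{\bar z}$ and $u_z$. For maps into $\C$, the inequality $\|u_z\|_p\leq(p^*-1)\|u_{\bar z}\|_p$ is Iwaniec's conjecture~\cite{Iw} on the Beurling--Ahlfors transform. It was recently proved by Agazzi et al.~\cite{A}, after Guerra~\cite{Gu} had treated the transform of real-valued functions. When $n=2$ the Siegel space is the disc, which embeds holomorphically and isometrically in $\ell^2$, so one could appeal to a Hilbert-valued form of the linear theory. When $n\geq3$ there is no such embedding~\cite{DL}. Our main step is an area inequality (Theorem~\ref{area}) whose proof uses the positivity of the K\"ahler kernel only on \emph{triples} of points, and this much positivity holds in every rank.

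The rest of the argument relies on known ideas. The use of an obstacle problem is modelled on the weak type estimate of Ouyang, Spector and Stockdale~\cite{OSS}. The auxiliary functions are Burkholder's~\cite{Bu}, and their integral representation comes from Baernstein and Montgomery-Smith~\cite{BM}. The passage from the plane to $M$ follows Calder\'on's transference principle~\cite{Cd}. We do not use the result of~\cite{A}.

In Section~\ref{Sec2} we translate the problem into one about maps from the plane. Section~\ref{Sec3} contains the area inequality, and Section~\ref{Sec4} the proof of the estimates. In Section~\ref{Sec5} we construct the examples which show that they are sharp.

\section{Pluricanonical LCAK metrics and maps into the matrix ball}\label{Sec2}

Manifolds are connected. As in~\cite{ADL}, the Nijenhuis tensor is normalized by
$$4N(X,Y)=[JX,JY]-[X,Y]-J[JX,Y]-J[X,JY].$$
The pointwise norm of a $2$-tensor is written $|\cdot|$. On $\C$ we use $z=x+iy$ and $dA=\frac i2dz\wedge d\bar z$, and subscripts denote partial derivatives.

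\subsection{The matrix ball}
Let $\B$ be the set of complex $k\times k$ matrices of operator norm less than $1$, and put
$$K(Z,W)=-\log\det(1-ZW^*)=\sum_{j\geq1}\frac1j\tr\big((ZW^*)^j\big).$$
The form $\omega=\frac i2\partial\bar\partial K(Z,Z)$ is the K\"ahler form of the metric
$$|V|_Z^2=\tr\big((1-ZZ^*)^{-1}V(1-Z^*Z)^{-1}V^*\big).$$
We shall use Calabi's diastasis $\cD$ and the function $\psi$ given by
$$\cD(Z,W)=K(Z,Z)+K(W,W)-2\Re K(Z,W),\qquad\psi(Z,W)=\tfrac12\Im K(Z,W).$$
Let $L_W$ be the $(1,0)$-form whose value at $Z$ is the differential at $Z$ of the holomorphic function $K(\cdot,W)-K(\cdot,Z)$. Then $\lambda=-\frac12\Im L_0$ satisfies $d\lambda=\omega$. On $\B\times\B$, let $\ell$ be the form $L_W$ in the variable $Z$, let $\lambda$ also be taken in the variable $Z$, and let a prime denote the exchange of $Z$ and $W$. Since $K(W,Z)=\overline{K(Z,W)}$, we have
\begin{equation}\label{dD}
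d\cD=-2\Re(\ell+\ell'),\qquad d\psi=\tfrac12\Im(\ell-\ell')+\lambda-\lambda'.
\end{equation}

\begin{lem}\label{three}
(a) If $Z_1,Z_2,Z_3\in\B$ and $e_1,e_2,e_3\in\C$ have sum zero, then $\sum_{j,l}e_j\bar e_lK(Z_j,Z_l)\geq0$.

(b) For a tangent vector $V$ at $Z$, we have $|L_W(V)|^2\leq\min\big(\cD(Z,W),k\big)\,|V|_Z^2$.
\end{lem}

\begin{proof}
For each $Z_0\in\B$, the M\"obius transformation
$$\gamma(Z)=(1-Z_0Z_0^*)^{-1/2}(Z-Z_0)(1-Z_0^*Z)^{-1}(1-Z_0^*Z_0)^{1/2}$$
is an automorphism of $\B$ which sends $Z_0$ to $0$ and satisfies (see~\cite{Hua})
$$K(\gamma Z,\gamma W)=K(Z,W)-K(Z,Z_0)-K(Z_0,W)+K(Z_0,Z_0).$$
All the quantities in the statement are therefore invariant under $\gamma$. In (a) we may assume that $Z_3=0$, and the claim becomes $|K(Z_1,Z_2)|^2\leq K(Z_1,Z_1)K(Z_2,Z_2)$. H\"older's inequality for Schatten norms gives
$$\big|\tr\big((Z_1Z_2^*)^j\big)\big|\leq\tr\big((Z_1Z_1^*)^j\big)^{1/2}\,\tr\big((Z_2Z_2^*)^j\big)^{1/2},$$
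and we conclude by the Cauchy--Schwarz inequality in $j$. In (b) we may assume that $Z=0$. Then $L_W(V)=\tr(VW^*)$, and $\tr(WW^*)$ is at most $k$ and at most $K(W,W)=\cD(0,W)$.
\end{proof}

For a smooth map $u:\C\to\B$ we always write
$$a=|u_z|_u,\qquad b=|u_{\bar z}|_u,\qquad\text{so that}\qquad u^*\omega=(a^2-b^2)\,dA.$$
By Lemma~\ref{three}(b), the form $\lambda$ is bounded. Hence, if $a$ and $b$ are bounded, Stokes' theorem gives
\begin{equation}\label{mean}
\int_{|z|<R}(a^2-b^2)\,dA=O(R).
\end{equation}

\subsection{The orbits of the Lee and anti-Lee fields}
Let $(M,g,J,F,\theta)$ be a compact pluricanonical LCAK manifold with $\theta\not\equiv0$, and take $k=n-1$. By~\cite[Proposition 12, Lemma 13 and Proposition 15]{ADL}, we have $\cL_TF=0$, the length of $\theta$ is constant, and $[T,JT]=0$. Cartan's formula and $\iota_{JT}F=-\theta$ give $\cL_{JT}F=0$. Let $\Phi_z$ be the time one flow of $xT+yJT$. This is an action of $\C$ which preserves $F$, the volume, the fields $T$ and $JT$, and their $F$-orthogonal complement $H$.

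\begin{lem}\label{orbit}
For each $o\in M$ there is a smooth map $u:\C\to\B$ such that, at the point $\Phi_z(o)$,
$$|N(T)|=\sqrt2\,|u_{\bar z}|_u,\qquad|D\theta-N(T)|=\sqrt2\,|u_z|_u,\qquad|D\theta|=\sqrt2\,|u_x|_u.$$
\end{lem}

\begin{proof}
For $X=T$ or $JT$, differentiating $g=F(\cdot,J\cdot)$ gives $\cL_Xg=-g(\cdot,J(\cL_XJ)\cdot)$. So $\cL_XJ$ is symmetric and anticommutes with $J$. It vanishes on $T$ and $JT$, because these fields commute. Since $\cL_Tg=2D\theta$ and $4N(T,\cdot)=\cL_{JT}J-J\cL_TJ$, we have, as symmetric endomorphisms of $H$,
\begin{equation}\label{lie}
D\theta=-\tfrac12J\cL_TJ,\qquad N(T)=-\tfrac14J\big(\cL_TJ+J\cL_{JT}J\big).
\end{equation}

Fix an $F$-compatible complex structure $J_0$ on $H_o$ and a unitary identification $(H_o,J_0)=\C^k$. For a complex symmetric matrix $Z$, let $\hat Z$ be the real endomorphism $v\mapsto Z\bar v$. The Cayley transform $I(Z)=(1-\hat Z)J_0(1-\hat Z)^{-1}$ identifies the symmetric matrices in $\B$ with the $F$-compatible complex structures on $H_o$. Using $J_0\hat Z=-\hat ZJ_0$, we find $dI_Z(V)=2J_0(1-\hat Z)^{-1}\hat V(1-\hat Z)^{-1}$, and then
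$$dI_Z(iV)=I(Z)\,dI_Z(V),\qquad\tr_\R\big(dI_Z(V)^2\big)=4\tr_\R\Big(\big((1-\hat Z^2)^{-1}\hat V\big)^2\Big)=8|V|_Z^2.$$
Define $u$ by $I(u(z))=(\Phi_z^*J)|_{H_o}$. Then $dI(u_x)$ and $dI(u_y)$ are the pull-backs of $\cL_TJ$ and $\cL_{JT}J$. By~\eqref{lie}, the pull-backs of $D\theta$, $N(T)$ and $D\theta-N(T)$ are $-\frac12dI(iV)$, with $V=u_x$, $u_{\bar z}$ and $u_z$ respectively. The squared norm of a symmetric endomorphism is the trace of its square, which is unchanged by pull-back. The lemma follows.
\end{proof}

\section{An area inequality}\label{Sec3}

This section is devoted to the following result.

\begin{thm}\label{area}
Let $u:\C\to\B$ be smooth. Let $\rho\in C_c^\infty(\C)$ be non-negative, and suppose that $m=1-\rho_{z\bar z}$ is positive. Then
$$\int_{\{\rho>0\}}(b^2-a^2)\,dA\leq\int_{\{\rho>0\}}\frac{b^2}m\,dA.$$
\end{thm}

We shall pair almost every point $z$ of $\{\rho>0\}$ with a point $z'$, in such a way that a single paraboloid touches the graph of $\rho$ from below at both points. The inequality then follows from Stokes' theorem on the surface of pairs. This surface is the shock set of a solution of the Burgers equation; see~\cite{Bog} for its generic singularities. We only need some dimension counts, which we include.

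We use three standard facts about semi-algebraic sets~\cite[Chapters 3 and 4]{vdD}. The frontier $\overline X\setminus X$ of a non-empty set $X$ has smaller dimension than $X$. For a semi-algebraic map defined on $X$, the points whose fibre has dimension at least $e$ form a semi-algebraic set of dimension at most $\dim X-e$. In a semi-algebraic family, the number of connected components is uniformly bounded.

\subsection{Touching paraboloids}
For a real function $\rho\in C^2_c(\C)$, put
$$G=z-\rho_{\bar z},\qquad m=1-\rho_{z\bar z},\qquad q=-\rho_{zz},\qquad\text{so that}\qquad d\bar G=q\,dz+m\,d\bar z.$$
For $\zeta\in\C$ and $0<t<1$, consider the function
$$E(z)=E_{\zeta,t}(z)=(1-t)|z|^2+t\rho(z)-2\Re(\bar\zeta z).$$
A \emph{minimizer} will always mean a global one. Define also
$$Q(z,z')=\frac{\rho(z)+d\rho_z(z'-z)-\rho(z')}{|z'-z|^2},\qquad s(z)=\sup_{z'\neq z}Q(z,z'),\qquad\tau(z)=\frac1{1+s(z)},$$
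where $d\rho_z$ is the differential of $\rho$ at $z$. The function $s$ is bounded and non-negative. By Taylor's formula, $C^2$ convergence of $\rho$ implies uniform convergence of $s$ and $\tau$. If $\rho\geq0$, then $s(z)=0$ exactly when $\rho(z)=0$, so
\begin{equation}\label{tau}
\{\tau<1\}=\{\rho>0\}.
\end{equation}

A point $z$ is critical for $E$ if and only if $\zeta=z-tG(z)$. In that case
$$E(z')-E(z)=t|z'-z|^2\Big(\frac{1-t}t-Q(z,z')\Big).$$
Hence $z$ is a minimizer if and only if $t\leq\tau(z)$, and it is the only one if $t<\tau(z)$. If $t=\tau(z)$, then either $z$ is a degenerate minimizer or there is a second minimizer; otherwise $(E(z')-E(z))/|z'-z|^2$ would have a positive lower bound. A critical point is a non-degenerate local minimum exactly when $1-tm>t|q|$.

Non-degenerate critical points $z_j$ depend smoothly on $(\zeta,t)$ wherever $\rho$ is smooth. Put
$$E_j=E(z_j),\qquad G_j=G(z_j),\qquad h_{jl}=G_l-G_j=\frac{z_l-z_j}t,\qquad\xi_j=d\zeta+G_j\,dt.$$
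We have $dE_j=-2\Re(\bar z_j\,d\zeta)-(|z_j|^2-\rho(z_j))\,dt$ and $E_j=t^2|G_j|^2-|\zeta|^2-t(|z_j|^2-\rho(z_j))$. So at a parameter where $E_j=E_l$,
\begin{equation}\label{dE}
d(E_l-E_j)=-2t\Big(\Re(\bar h_{jl}\,\xi_j)+\tfrac12|h_{jl}|^2dt\Big).
\end{equation}
For distinct $z_1,z_2,z_3$, the vectors $(h_{12},|h_{12}|^2)$ and $(h_{13},|h_{13}|^2)$ of $\R^3$ are independent. Therefore $E_1=E_2$ defines a smooth surface in the space of parameters, and $E_1=E_2=E_3$ defines a smooth curve. We call these curves the \emph{triple curves}.

\begin{lem}\label{generic}
Let $\Delta=\{|z|<R\}$ and $\chi=\max(R^2-|z|^2,0)^3$. Every real $\rho_0\in C_c^\infty(\Delta)$ is a $C^2$ limit of functions $\rho=\chi P$, with $P$ a real polynomial, which have the following properties. Here $\zeta\in\C$, $0<t<1$, and all points $z,z',z_j$ are taken in $\Delta$.
\begin{enumerate}[label=(G\arabic*)]
\item There are finitely many $(\zeta,t,z_1,\dots,z_4)$ such that the $z_j$ are distinct critical points of $E$ with the same value.
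\item The set of $(\zeta,t,z)$ such that $z$ is a degenerate local minimum of $E$ has dimension at most one.
\item There are finitely many $(\zeta,t,z,z')$ such that $z$ is a degenerate local minimum and $z'\neq z$ is a critical point with the same value.
\end{enumerate}
\end{lem}

\begin{proof}
Polynomials approximate $\rho_0/\chi$ in $C^2(\overline\Delta)$. It is thus enough to show that the properties hold for a dense set of $P$ in the space $\mathcal P$ of polynomials of degree at most $d$, for each large $d$. By Hermite interpolation, the $3$-jets of $\chi P$ at any four distinct points of $\Delta$ can be prescribed freely.

In (G1) there are $11$ real parameters and, for each value of them, $8+3$ independent affine conditions on $P$. At a degenerate local minimum there is a unit vector $v$ with
$$dE=0,\qquad d^2E(v,\cdot)=0,\qquad d^3E(v,v,v)=0.$$
Counting $v$, this gives $6$ parameters and $5$ independent conditions in (G2), and $8$ parameters and $8$ independent conditions in (G3). The three semi-algebraic incidence sets therefore have dimensions at most $\dim\mathcal P$, $\dim\mathcal P+1$ and $\dim\mathcal P$. Outside a subset of $\mathcal P$ of positive codimension, their fibres have dimensions at most $0$, $1$ and $0$.
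\end{proof}

\subsection{The surface of pairs}

\begin{prop}\label{pairs}
Let $\rho=\chi P$ satisfy (G1)--(G3) and $m>0$. Let $t_0\in(0,1)$ be a regular value of $t$ on the triple curves of critical points in $\Delta$, and suppose that $\{\tau\leq t_0\}$ lies in a compact subset of $\Delta$. Then, for every smooth $u:\C\to\B$,
$$\int_{\{\tau\leq t_0\}}\Big(t_0(a^2-b^2)+\frac{b^2}m\Big)dA\geq0.$$
\end{prop}

\begin{proof}
\emph{Step 1: the surface.} Let $S\subset\R^7$ be the set of $(\zeta,t,z,z')$ such that $0<t\leq t_0$ and $z\neq z'$ are minimizers of $E_{\zeta,t}$. On $S$ we have $t=\tau(z)=\tau(z')$. So $z$ and $z'$ stay in a compact subset of $\Delta$, the value $t$ is bounded away from $0$, and $S$ is a bounded semi-algebraic set.

By (G1) and (G3), only finitely many parameters with $t\leq t_0$ have at least four minimizers, or have several minimizers one of which is degenerate. Each of them has finitely many minimizers. It follows that the set $\mathcal T$ of $(\zeta,t,z_1,z_2,z_3)$, with $t\leq t_0$ and three distinct minimizers, has dimension at most one. Hence its frontier is finite. Let $Y$ be the finite set consisting of the exceptional parameters above and of the parameters of the frontier points of $\mathcal T$.

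Away from $Y$, the set $S$ is locally given by $E_1=E_2$ and $t\leq t_0$, together with $E_3\geq E_1$ when there is a third minimizer. So it is a smooth surface with corners, whose boundary lies over $\{t=t_0\}$ and over the triple curves. The projection $(\zeta,t,z,z')\mapsto z$ is a bijection from $S$ onto $\{\tau\leq t_0\}$, after removing null sets. Indeed, $z$ determines $t=\tau(z)$ and $\zeta$. By (G2), almost every $z$ is non-degenerate and so has a partner $z'$, and the points with several partners come from $\mathcal T$.

We denote by a prime the pull-back under the involution of $S$ which exchanges $z$ and $z'$. Put $h=G'-G=(z'-z)/t$ and
\begin{equation}\label{xi}
\xi=d\zeta+G\,dt=dz-t\,dG=(1-tm)\,dz-t\bar q\,d\bar z.
\end{equation}
By~\eqref{dE}, we have $\Re(\xi/h)=-\frac12dt$ on $S$. Thus, with the real $1$-form $\varphi=\Im(\xi/h)$,
\begin{equation}\label{phi}
\xi=h\big(i\varphi-\tfrac12dt\big),\qquad\xi'=h\big(i\varphi+\tfrac12dt\big),\qquad\varphi'=-\varphi.
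\end{equation}
The forms $\varphi$ and $dt$ are a coframe of $S$, and computing $\frac i2\xi\wedge\bar\xi$ in two ways gives
$$\tfrac12|h|^2\,\varphi\wedge dt=\big((1-tm)^2-t^2|q|^2\big)\,dA.$$
We orient $S$ by $\varphi\wedge dt$. Then the projection to $z$ is an orientation preserving local diffeomorphism, and the involution reverses the orientation.

Since $d\xi=dG\wedge dt$, differentiating~\eqref{phi} gives $h\,d\varphi=\varphi\wedge dh-\frac i2(dG+dG')\wedge dt$. Taking conjugates and using~\eqref{phi} again, we obtain
\begin{equation}\label{dphi}
i\big(\xi\wedge d\bar G-\xi'\wedge d\bar G'\big)=h\Big(\varphi\wedge d\bar h+\tfrac i2(d\bar G+d\bar G')\wedge dt\Big)=|h|^2d\varphi.
\end{equation}

\emph{Step 2: two differential forms.} Pull back $\cD,\psi,\ell,\lambda,\omega$ to $S$ by $(Z,W)=(u(z),u(z'))$, and define
\begin{align*}
\alpha&=(t_0-t)\,\omega+\Re\Big(\frac ih\,\xi\wedge\ell\Big)-\frac{\cD}{|h|^2}\,\frac i2\,\xi\wedge d\bar G,\\
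\beta&=(t_0-t)(\lambda-\lambda')-\psi\,dt-\tfrac12\cD\,\varphi.
\end{align*}
By~\eqref{phi}, the middle term of $\alpha$ is $-\varphi\wedge\Re\ell+\frac12dt\wedge\Im\ell$. Hence~\eqref{dD} and~\eqref{dphi} yield
\begin{equation}\label{exact}
\alpha-\alpha'=(t_0-t)(\omega-\omega')+\tfrac12\varphi\wedge d\cD+dt\wedge(d\psi-\lambda+\lambda')-\tfrac12\cD\,d\varphi=d\beta.
\end{equation}
On the other hand, with $L=L_{u(z')}$, Equation~\eqref{xi} gives
$$\tfrac i2\,\xi\wedge\ell=\big((1-tm)L(u_{\bar z})+t\bar qL(u_z)\big)dA,\qquad\tfrac i2\,\xi\wedge d\bar G=\big((1-tm)m+t|q|^2\big)dA.$$
Put $\kappa=\sqrt{\cD}/|h|$. Using Lemma~\ref{three}(b) and $1-tm>0$, we get
\begin{equation}\label{upper}
\begin{aligned}
\frac{\alpha}{dA}&\leq(t_0-t)(a^2-b^2)+(1-tm)\big(2\kappa b-m\kappa^2\big)+t\big(2\kappa|q|a-\kappa^2|q|^2\big)\\
&\leq(t_0-t)(a^2-b^2)+(1-tm)\frac{b^2}m+ta^2=t_0(a^2-b^2)+\frac{b^2}m.
\end{aligned}
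\end{equation}

\emph{Step 3: the sign of $\beta$ on the boundary.} Recall that a tangent vector $v$ to the boundary is positive if $(\varphi\wedge dt)(\nu,v)>0$ for an outward vector $\nu$. On $\{t=t_0\}$ this means $\varphi(v)<0$, and so $\beta(v)=-\frac12\cD\,\varphi(v)\geq0$.

Consider now a triple curve, with minimizers $z_1,z_2,z_3$. Six sheets of $S$ end on it, three for each cyclic ordering. We treat the sheets $(z,z')=(z_j,z_{j+1})$, with indices modulo $3$; the other three are obtained by relabelling. Put
$$e_1=\bar h_{23},\qquad e_2=\bar h_{31},\qquad e_3=\bar h_{12}.$$
These numbers have sum zero, so $\sigma=\Im(e_j\bar e_{j+1})$ does not depend on $j$. The sheet $(z_1,z_2)$ is defined by $E_3-E_1\geq0$. By~\eqref{dE} and~\eqref{phi}, along its boundary we have
$$-\frac1{2t}\,d(E_3-E_1)=\sigma\,\varphi-\tfrac12\Re(e_1\bar e_2)\,dt,$$
and this form is positive on outward vectors. Hence a positive tangent vector $v$ is given by
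\begin{equation}\label{v}
dt(v)=\sigma,\qquad\varphi(v)=\tfrac12\Re(e_1\bar e_2).
\end{equation}
By~\eqref{phi}, it satisfies $\xi_1(v)=\frac i2e_1\bar e_2\bar e_3$ and $\xi_2(v)=\frac i2e_2\bar e_3\bar e_1$. The second formula is the cyclic permutation of the first. So the three sheets give the same vector $v$ in the space of parameters, and~\eqref{v} holds for each of them after permuting the indices.

When we add the three values of $\beta(v)$, the terms in $\lambda$ cancel. Write $K_{jl}=K(u(z_j),u(z_l))$, and similarly for $\cD$ and $\psi$. Since $K_{jl}=\frac12(K_{jj}+K_{ll}-\cD_{jl})+2i\psi_{jl}$ and $\sum e_j=0$, the sum equals
$$-\sum_{j=1}^3\Big(\sigma\,\psi_{j,j+1}+\tfrac14\Re(e_j\bar e_{j+1})\,\cD_{j,j+1}\Big)=\frac14\sum_{j,l=1}^3e_j\bar e_lK_{jl}.$$
This is non-negative by Lemma~\ref{three}(a).

\emph{Step 4: Stokes' theorem.} Let $S_{\varepsilon,\delta}$ be the part of $S$ where $(\zeta,t)$ is at distance at least $\varepsilon$ from $Y$ and $|z-z'|\geq\delta$. It is compact and invariant under the involution. For small generic $\varepsilon$ and $\delta$, its boundary is piecewise smooth, by Sard's theorem. By the choice of $Y$, for fixed $\varepsilon$ and small $\delta$ the condition $|z-z'|\geq\delta$ removes nothing from the triple curves. So Step 3 applies to the whole boundary except for two curves: $\Gamma_1$, where the distance to $Y$ is $\varepsilon$, and $\Gamma_2$, where $|z-z'|=\delta$.

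These curves belong to a semi-algebraic family. Their intersections with hyperplanes thus have a bounded number of components. By the area formula, for every linear function $f$ on $\R^7$, the integral $\int_{\Gamma_j}|df|$ is at most a fixed constant times the measure of $f(\Gamma_j)$. We also have $\cD=O(|z-z'|^2)$, $\psi=O(|z-z'|)$ and $|h|\geq|z-z'|$, whence
$$|\beta(v)|\leq C\big(|z-z'|\,|v|+|d(z-z')(v)|\big)$$
for every tangent vector $v$. The curve $\Gamma_2$ has bounded length and $\int_{\Gamma_2}|d(z-z')|=O(\delta)$, so $\int_{\Gamma_2}\beta=O(\delta)$. As $\varepsilon\to0$, the curve $\Gamma_1$ lies in shrinking balls around the finitely many points $(\zeta,t,z,z')$ for which $(\zeta,t)\in Y$ and $z,z'$ are minimizers, possibly equal. Its length therefore tends to zero uniformly in $\delta$, and so does $\int_{\Gamma_1}\beta$.

Since the involution reverses the orientation, Equations~\eqref{exact} and~\eqref{upper} now give
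$$2\int_{S_{\varepsilon,\delta}}\Big(t_0(a^2-b^2)+\frac{b^2}m\Big)dA\geq2\int_{S_{\varepsilon,\delta}}\alpha=\int_{\partial S_{\varepsilon,\delta}}\beta\geq\int_{\Gamma_1\cup\Gamma_2}\beta.$$
Let $\delta\to0$ and then $\varepsilon\to0$. The right-hand side tends to zero. By Step 1 and dominated convergence, the left-hand side tends to twice the integral in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{area}]
Choose $\Delta$ containing $\supp\rho$, and functions $\rho_j\to\rho$ as in Lemma~\ref{generic}. Then $m_j\to m$ and $\tau_j\to\tau$ uniformly. For almost every $t_0\in(0,1)$, the set $\{\tau=t_0\}$ is null and $t_0$ is a regular value of $t$ on the triple curves of every $\rho_j$. Fix such a $t_0$. For large $j$ we have $m_j>0$, and $\{\tau_j\leq t_0\}\subset\supp\rho$ by~\eqref{tau}. We apply Proposition~\ref{pairs} to $\rho_j$ and let $j\to\infty$, which gives the same inequality for $\rho$. Finally we let $t_0\to1$ and use~\eqref{tau}.
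\end{proof}

\section{Estimates for the Lee form}\label{Sec4}

\subsection{An obstacle problem}
Let $B$ be the closed unit disc.

\begin{lem}\label{obstacle}
Let $f:\C\to(0,\Lambda]$ be continuous and positive on $B$, and equal to $\frac12$ outside $B$. There is a function $\rho\geq0$, which lies in $W^{2,p}$ for every $p<\infty$ and whose support $\Sigma$ is contained in $\{|z|^2\leq1+2\Lambda\}$, such that
$$\rho_{z\bar z}=(1-f)\one_\Sigma\ \text{ a.e.},\qquad f\leq1\ \text{ a.e. outside }\Sigma.$$
Moreover, every smooth map $u:\C\to\B$ satisfies
\begin{equation}\label{bal}
\int_\Sigma(b^2-a^2)\,dA\leq\int_\Sigma\frac{b^2}f\,dA.
\end{equation}
\end{lem}

\begin{proof}
We solve the classical obstacle problem~\cite[Chapter 1]{Fr} in a large disc, with zero boundary values. Its solution $\rho$ is the least non-negative function with $\rho_{z\bar z}\leq1-f$. It lies in every $W^{2,p}$, and $\rho_{z\bar z}=1-f$ on $\{\rho>0\}$. There is a non-negative radial $C^{1,1}$ function $w$, vanishing for $|z|^2\geq1+2\Lambda$, with $w_{z\bar z}=-\Lambda$ on $B$ and $w_{z\bar z}=\frac12$ on the remaining annulus. Then $\rho\leq w$, which bounds the support.

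At almost every point $z_0$ of $\{\rho=0\}$, the function $\rho$ is twice differentiable with zero Hessian, $f$ is continuous, and $f(z_0)\leq1$. Suppose that such a point lies in $\Sigma$ and that $1-f\geq c>0$ near it. For $z_1$ close to $z_0$ with $\rho(z_1)>0$, the function $\rho-c|z-z_1|^2$ is subharmonic on $\{\rho>0\}$ near $z_0$. The maximum principle gives $\max_{|z-z_1|=r}\rho\geq cr^2$ for small $r$. Letting $z_1\to z_0$ contradicts $\rho=o(|z-z_0|^2)$. Hence $f=1$ almost everywhere on $\Sigma\cap\{\rho=0\}$, and the formula for $\rho_{z\bar z}$ follows.

Finally, convolve $\rho$ with a mollifier which is positive exactly on $\{|z|<\delta\}$, and apply Theorem~\ref{area}. As $\delta\to0$, the positivity sets decrease to $\Sigma$. The functions $m$ have a uniform positive lower bound and converge to $f$ almost everywhere on $\Sigma$. This proves~\eqref{bal}.
\end{proof}

\subsection{Burkholder's function}
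For $a,b\geq0$ and $r>0$, put
$$V_r(a,b)=\big((b-r)^2-a^2\big)\,\one_{\{a+b>r\}}.$$
It is immediate that
\begin{equation}\label{V}
V_r(a,b)\leq(b-r)^2-a^2,\qquad\text{and}\qquad V_r(a,b)\leq0\ \text{ if }b\leq r.
\end{equation}

\begin{prop}\label{plane}
Let $u:\C\to\B$ be smooth, with $a$ and $b$ bounded. Suppose that, as $R\to\infty$, the functions $z\mapsto b(Rz)$ converge weakly in $L^2(B)$ to a constant $b_\infty$. Then, for every $r>0$,
$$\limsup_{R\to\infty}\frac1{\pi R^2}\int_{|z|<R}V_r(a,b)\,dA\leq0.$$
\end{prop}

\begin{proof}
Replacing $u(z)$ by $u(z/r)$, we may assume that $r=1$. If $b_\infty\geq1$, then~\eqref{V} and~\eqref{mean} bound the upper limit by $1-2b_\infty<0$.

Suppose that $b_\infty<1$. Write $a_R(z)=a(Rz)$ and $b_R(z)=b(Rz)$. Apply Lemma~\ref{obstacle} to the function $f_R$ which equals $b_R+1/R$ on $B$ and $\frac12$ elsewhere, and let $\rho_R$ and $\Sigma_R$ be the resulting function and support. The $\rho_R$ have supports in a fixed disc and are bounded in every $W^{2,p}$, so they form a precompact family in $C^1$. Moreover
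$$\int|(\rho_R)_z|^2\,dA=\int(f_R-1)\rho_R\,dA.$$
The weak limit of $f_R$ is less than $1$, so every limit point of $\rho_R$ is zero. Hence $(\rho_R)_{z\bar z}\to0$ weakly in $L^2$. Integrating over $\C\setminus B$ and over $B$, we find that the area of $\Sigma_R\setminus B$ tends to zero and that
\begin{equation}\label{mass}
\int_{\Sigma_R\cap B}(1-b_R)\,dA=o(1).
\end{equation}
Now apply~\eqref{bal} to the map $z\mapsto u(Rz)$ and divide by $R^2$. Since $b_R^2/f_R\leq b_R$ on $B$, we get
$$\int_{\Sigma_R\cap B}(b_R^2-a_R^2-b_R)\,dA\leq o(1).$$
Adding~\eqref{mass} gives $\int_{\Sigma_R\cap B}\big((b_R-1)^2-a_R^2\big)dA\leq o(1)$. On $B\setminus\Sigma_R$ we have $b_R\leq1$ almost everywhere. By~\eqref{V}, we conclude that $\int_BV_1(a_R,b_R)\,dA\leq o(1)$.
\end{proof}

\subsection{The main estimates}

\begin{thm}\label{main}
Let $(M,g,J,F,\theta)$ be a compact pluricanonical LCAK manifold, and let $\mu$ be a Borel probability measure invariant under the flows of $T$ and $JT$. Then, with norms taken in $L^p(\mu)$:
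\begin{enumerate}[label=(\roman*)]
\item $(p^*-1)^{-1}\|N(T)\|_p\leq\|D\theta-N(T)\|_p\leq(p^*-1)\|N(T)\|_p$ for $1<p<\infty$;
\item $r\,\mu\{|D\theta|\geq r\}\leq2\|N(T)\|_1$ for $r>0$;
\item if $|N(T)|\leq\Lambda$ and $0<c<1/\Lambda$, then $\int_Me^{c|D\theta|}d\mu\leq(1+c\Lambda)/(1-c\Lambda)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\theta\not\equiv0$. In this proof $a=|D\theta-N(T)|$ and $b=|N(T)|$ are functions on $M$. By Lemma~\ref{orbit}, their restrictions to an orbit are, up to the common factor $\sqrt2$, the functions $a$ and $b$ of a map $u:\C\to\B$. For every continuous function $\phi$ on $M$, invariance of $\mu$ gives
$$\int_M\phi\,d\mu=\int_M\Big(\frac1{\pi R^2}\int_{|z|<R}\phi(\Phi_z(o))\,dA\Big)d\mu(o).$$
By the ergodic theorem for actions of $\R^2$~\cite[Theorem 7.2]{JKO}, for $\mu$-almost every $o$ the functions $z\mapsto\phi(\Phi_{Rz}(o))$ converge weakly in $L^2_{loc}$ to a constant as $R\to\infty$. We may therefore apply Proposition~\ref{plane} to $u(z)$, and also to $u(\bar z)$, for which the roles of $a$ and $b$ are exchanged. Together with~\eqref{mean} and Fatou's lemma for bounded functions, this gives for all $r>0$
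\begin{equation}\label{key}
\int_M(a^2-b^2)\,d\mu=0,\qquad\int_MV_r(a,b)\,d\mu\leq0,\qquad\int_MV_r(b,a)\,d\mu\leq0.
\end{equation}
The same two inequalities then hold for $U_r(a,b)=V_r(a,b)+a^2-b^2$. This function equals $r^2-2rb$ when $a+b\geq r$, and $a^2-b^2$ otherwise.

(i) The case $p=2$ is the first equation in~\eqref{key}. For the other exponents, direct integration gives
\begin{align*}
\int_0^\infty r^{p-3}V_r(b,a)\,dr&=\frac{2(a+b)^{p-1}}{p(p-1)(p-2)}\big(a-(p-1)b\big)&&(p>2),\\
\int_0^\infty r^{p-3}U_r(a,b)\,dr&=\frac{2(a+b)^{p-1}}{p(2-p)}\Big(a-\frac b{p-1}\Big)&&(1<p<2),
\end{align*}
and the integrals of the absolute values are $O((a+b)^p)$. So in both cases
$$\int_M\big(a-(p^*-1)b\big)(a+b)^{p-1}d\mu\leq0.$$
Burkholder's elementary inequality~\cite{Bu} states that, for $a,b\geq0$,
$$a^p-(p^*-1)^pb^p\leq p\Big(1-\frac1{p^*}\Big)^{p-1}\big(a-(p^*-1)b\big)(a+b)^{p-1}.$$
Hence $\|a\|_p\leq(p^*-1)\|b\|_p$. Since~\eqref{key} is symmetric in $a$ and $b$, we also get $\|b\|_p\leq(p^*-1)\|a\|_p$.

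(ii) We have $|D\theta|\leq a+b$ and $U_r(a,b)\geq r^2\one_{\{a+b\geq r\}}-2rb$. It suffices to integrate the latter inequality.

(iii) We compute
$$\int_0^\infty e^{cr}V_r(b,a)\,dr=\frac2{c^3}\Big((1-cb)e^{c(a+b)}-1-ca\Big)-\frac{a^2-b^2}c.$$
By~\eqref{key}, it follows that $(1-c\Lambda)\int_Me^{c(a+b)}d\mu\leq1+c\|a\|_1$. Finally, $\|a\|_1\leq\|a\|_2=\|b\|_2\leq\Lambda$.
\end{proof}

\begin{cor}\label{criterion}
In the setting of Theorem~\ref{main}, put $\mathcal I=\int_Mg(N(T),D\theta)\,d\mu$. Then $\|D\theta\|_2^2=2\mathcal I$ and, for every $p\geq2$,
$$\|D\theta\|_p^p\leq\sqrt{2\mathcal I}\,\big((2p-2)\|N(T)\|_{2p-2}\big)^{p-1}.$$
In particular, if $\mathcal I\leq0$, then $D\theta=0$ on the support of $\mu$.
\end{cor}

\begin{proof}
The identity is Theorem~\ref{main}(i) for $p=2$. By the Cauchy--Schwarz inequality, we have $\|D\theta\|_p^p\leq\|D\theta\|_2\|D\theta\|_{2p-2}^{p-1}$. We bound the last factor by Theorem~\ref{main}(i) with the exponent $2p-2$.
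\end{proof}

\section{Explicit examples on Hopf manifolds}\label{Sec5}

Let $M=S^1\times S^{2n-1}$ carry its standard Vaisman structure $(g,J,F,\theta)$ with $|\theta|=1$, and let $\mu$ be the normalized volume. The fields $T$ and $JT$ generate a free action of a rectangular torus $\mathbb T$, which preserves the whole structure and has quotient $\C P^{n-1}$. Over a small ball $O$ in the quotient, choose a trivialization $O\times\mathbb T$ and a $\mathbb T$-invariant unitary frame of $H$. In this trivialization $\mu$ is a product measure.

Take $f\in C^\infty(\mathbb T,\C)$ and $\chi\in C_c^\infty(O,[0,1])$, with $\chi=1$ on some open set. Let $P_0$ be the matrix $\operatorname{diag}(1,0,\dots,0)$. For small $\varepsilon>0$, define $J_\varepsilon$ to be $J$ on the span of $T$ and $JT$, and to be the Cayley transform $I(\varepsilon\chi fP_0)$ on $H$. Then $J_\varepsilon$ is adapted to $(F,\theta)$ in the sense of~\cite{ADL}. By~\cite[Theorem 14]{ADL} it defines a pluricanonical LCAK structure, which has the same $T$, $JT$ and $\mu$. The proof of Lemma~\ref{orbit} shows that for this structure
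\begin{equation}\label{example}
\big(|N(T)|,\ |D\theta-N(T)|,\ |D\theta|\big)=\frac{\sqrt2\,\varepsilon\chi}{1-\varepsilon^2\chi^2|f|^2}\,\big(|f_{\bar z}|,\ |f_z|,\ |f_x|\big).
\end{equation}

\begin{thm}\label{sharp}
Let $n\geq2$, and consider the structures $J_\varepsilon$ on $S^1\times S^{2n-1}$. Neither constant in Theorem~\ref{main}(i) can be improved, for any $1<p<\infty$, and the constant $2$ in Theorem~\ref{main}(ii) cannot be lowered. With $\Lambda=\max|N(T)|$, the integrals $\int_Me^{|D\theta|/\Lambda}d\mu$ are unbounded. The ratio $\|D\theta\|_p/\|N(T)\|_p$ is unbounded for $p=1$ and for $p=\infty$.
\end{thm}

\begin{proof}
In each case we choose $f$ and $\chi$, and then let $\varepsilon\to0$ in~\eqref{example}. A compactly supported function on $\C$ is regarded, after a dilation, as a function on $\mathbb T$.

By Lehto's examples~\cite{Le}, the supremum of $\|f_z\|_p/\|f_{\bar z}\|_p$ over $C_c^\infty(\C)$ is at least $p^*-1$. This proves that the upper bound in (i) is optimal. Replacing $f$ by $\bar f$ treats the lower bound.

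For (ii), take $f=f_1(x)+if_2(y)$ with real periodic $f_j$ such that $|f_j'|\leq1$, with equality outside a set of small measure. Each $f_j'$ then takes each of the values $\pm1$ on almost half of its period. So $|f_x|=1$ on almost all of $\mathbb T$, while $|f_{\bar z}|=\frac12|f_1'-f_2'|$ has mean close to $\frac12$. Choose $\chi$ close in $L^1$ to the indicator function of a set, and $r=\sqrt2\,\varepsilon$. Then $r\,\mu\{|D\theta|\geq r\}/\|N(T)\|_1$ is as close to $2$ as we wish.

Next, fix a small $r_0>0$ and let $f=z\,w(\log|z|^2)$. Here $w$ is smooth and non-increasing, $|w'|\leq1$, $w$ vanishes on $[\log r_0^2,\infty)$ and is constant near $-\infty$, and $w'=-1$ on $[\log\delta^2,\log r_0^2-1]$. Then $\max|f_{\bar z}|=1$, while
$$|f_x|\geq w-2\geq\log(r_0^2/|z|^2)-3\qquad\text{for }\delta\leq|z|\leq r_0/2.$$
Thus $\int e^{|f_x|}dA$ and $\max|f_x|$ tend to infinity as $\delta\to0$. This proves the statements about the exponential integral and about $p=\infty$.

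Finally, let $f$ be $\bar z/(|z|^2+\delta)$ multiplied by a fixed cut-off function equal to $1$ near $0$. Near $0$ we have $f_{\bar z}=\delta/(|z|^2+\delta)^2$ and $f_z=-\bar z^2/(|z|^2+\delta)^2$. So $\|f_{\bar z}\|_1$ stays bounded as $\delta\to0$, whereas $\|f_x\|_1\geq\|f_z\|_1-\|f_{\bar z}\|_1$ tends to infinity.
\end{proof}

\begin{rem}
The best constant in the derived estimate $\|D\theta\|_p\leq C\|N(T)\|_p$ lies between $p^*-1$ and $p^*$. For the lower bound, replace a compactly supported $f$ by $f(e^{i\phi}z)$ in~\eqref{example}, and note that the mean over $\phi$ of $|e^{2i\phi}f_z+f_{\bar z}|^p$ is at least $|f_z|^p$. For $p=2$ the best constant is $2$, as one sees by taking $f=f(x)$. We do not determine its exact value for $p\neq2$.
\end{rem}

\end{document}
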